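\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def \RR {{\mathbb R}}
\def \SS {{\mathbb S}}
\def \EE {{\mathbb E}}
\def \one {{\mathbf 1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dive}{div}

\title[The Rechester-Rosenbluth law]{The Rechester-Rosenbluth law for anisotropic diffusion and Fokker-Planck}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Heat conduction across a chaotic magnetic field is usually estimated by the formula of Rechester and Rosenbluth, in which the effective conductivity decays like the inverse logarithm of the anisotropy. We prove this law, with its constant, for every smooth nonvanishing incompressible field on a closed three-manifold whose field lines are diffusive. Neither ergodicity nor uniform hyperbolicity is assumed, and the result is unconditional for Anosov fields. We also obtain the transition from subdiffusion to diffusion, and the same law for a Fokker-Planck equation with pitch-angle scattering. The proofs compare these models with ballistic transport, by duality and at a prescribed resolution.
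\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the {\em anisotropic diffusion equation}
\begin{equation}\label{AD}
\partial_t\Theta=X^2\Theta+\epsilon^2\Delta\Theta,\qquad 0<\epsilon\ll1,
\end{equation}
on a closed connected Riemannian manifold $M$ of dimension three. Here $X$ is a smooth nowhere vanishing vector field, whose flow $\varphi_t$ preserves a smooth positive probability measure $\mu$. The Laplacian is defined by $\langle-\Delta a,b\rangle=\langle\nabla a,\nabla b\rangle$, where $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\mu)$. All functions are real.

Equation \eqref{AD} models the temperature of a magnetized plasma, which conducts heat far better along the field lines than across them. A mean temperature gradient is a smooth closed one-form $\omega$. Setting $f:=\omega(X)$, the {\em effective conductivity} in the direction $\omega$ is
\begin{equation}\label{kappa}
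\kappa_\epsilon:=\min_{u\in H^1(M)}\ \|f+Xu\|^2+\epsilon^2\|\omega+du\|^2 .
\end{equation}
For a periodic field in $\RR^3$ and $\omega=dx^1$, this is the homogenized coefficient in the direction $x^1$. The usual conduction energy of a nonvanishing divergence-free field $B$, with conductivities $\chi_\parallel>\chi_\perp$, is a constant multiple of the one in \eqref{kappa}. To see this, take $X=B/|B|^2$, $d\mu$ proportional to $|B|^2dx$, the metric $|B|^2dx^2$, and $\epsilon^2=\chi_\perp/(\chi_\parallel-\chi_\perp)$.

Our goal is the behavior of $\kappa_\epsilon$ when the field lines are chaotic. Throughout, we write
\begin{equation*}
L:=\log(1/\epsilon),
\end{equation*}
limits are taken as $\epsilon\to0$ unless stated otherwise, and constants $C$ do not depend on $\epsilon$.

Rechester and Rosenbluth \cite{RR} gave the following heuristic answer in 1978. Suppose that nearby field lines separate at the rate $\lambda$, and that each line wanders in the direction $\omega$ with a diffusion coefficient $D$. A particle moves back and forth on a line, and retraces its steps until a transversal displacement of size $\epsilon$ has been amplified to size one. This takes a length $L/\lambda$, which suggests
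\begin{equation}\label{RRlaw}
\kappa_\epsilon\approx\frac{\lambda D}{\log(1/\epsilon)}.
\end{equation}

Formula \eqref{RRlaw} is a standard tool in magnetic confinement and in astrophysics; see \cite{St,KOK,I,CC} for formal derivations and refinements. Rigorous work on \eqref{AD} is more recent. Variational bounds are developed in \cite{HHP}, and integrable and nearly integrable fields are analyzed in \cite{DGG}. Much more is known for the first order operator $X-\epsilon^2\Delta$. For it, mixing enhances dissipation \cite{CKRZ,CDE}, and the dissipation time is logarithmic for contact Anosov flows \cite{TZ}. Those results concern decay rates and do not determine \eqref{kappa}. We know of no earlier proof of \eqref{RRlaw} for any chaotic field, even up to a multiplicative constant.\\

We now define the two quantities in \eqref{RRlaw}. The flow preserves volume and the direction $X$ is neutral, so the Lyapunov exponents at almost every $x$ are $\lambda(x),0,-\lambda(x)$, with
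\begin{equation}\label{lyap}
\lambda(x)=\lim_{t\to\pm\infty}|t|^{-1}\log\|d\varphi_t(x)\|\geq0.
\end{equation}
The function $\lambda$ is bounded and invariant under the flow. The displacement of a field line in the direction $\omega$ is $S_T:=\int_0^Tf\circ\varphi_t\,dt$.

\begin{definition}\label{def:diff}
The field lines are {\em diffusive} in the direction $\omega$ if the family $\{S_T^2/T\}_{T\geq1}$ is uniformly integrable and there is an invariant function $D\in L^1(\mu)$ such that, for every invariant measurable set $A$,
\begin{equation*}
\lim_{T\to\infty}\frac1{2T}\int_AS_T^2\,d\mu=\int_AD\,d\mu=:D_A.
\end{equation*}
\end{definition}

For an ergodic flow, $D$ is the usual field line diffusion coefficient. Uniform integrability holds as soon as $\|S_T\|_{L^q}=O(\sqrt T)$ for some $q>2$. The definition allows chaotic regions and regular islands to coexist.

Two related quantities will be studied along with $\kappa_\epsilon$. The first is the displacement $Y_t:=\int_0^t\omega\circ dx_s$ of the stationary diffusion $x_t$ generated by $X^2+\epsilon^2\Delta$. Its variance will be described by
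\begin{equation*}
F_\lambda(t):=\lambda t+\frac{2}{\pi^2\lambda}\sum_{k\geq1}\frac{1-e^{-\pi^2\lambda^2k^2t}}{k^2}\quad(\lambda>0),\qquad F_0(t):=2\sqrt{t/\pi}.
\end{equation*}
The second comes from the {\em Fokker-Planck operator} with pitch-angle scattering,
\begin{equation}\label{FP}
\mathcal G:=pX+\nu\Delta_\theta+\epsilon^2\Delta,\qquad (x,\theta)\in M\times\SS^2,\quad p:=\theta_3,
\end{equation}
where $\nu>0$ is a fixed collision frequency and the mirror force is neglected. We give $\SS^2$ its normalized measure. The effective diffusivity of \eqref{FP} is
\begin{equation}\label{K}
K_\epsilon:=\nu\|\nabla_\theta G\|^2+\epsilon^2\|\omega+d_xG\|^2,\quad\text{where}\quad-\mathcal GG=pf+\epsilon^2\dive\omega.
\end{equation}

Our comparison with ballistic transport is in the spirit of the analysis of narrow beams by Bal and Palacios \cite{BP}. They compare a weakly diffusive equation with ballistic transport by pairing it with solutions of the backward problem, and they measure the error with test functions of a prescribed resolution. The ballistic model is accurate at resolutions coarser than the beam width $\epsilon$, and it fails at that width. Here the ballistic solution $f\circ\varphi_t$ has details of size $e^{-\lambda|t|}$, which reach $\epsilon$ when $|t|=L/\lambda$. For shorter times it provides an approximate solution, and hence an upper bound. For longer times it is invisible to the true solution, so a backward ballistic solution may be cut off at no cost, and this gives a lower bound. Our main result is the following.

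\begin{theorem}\label{thm:main}
Assume that the field lines are diffusive in the direction $\omega$. Then:
\begin{itemize}
\item[(i)] $\displaystyle\lim_{\epsilon\to0}L\,\kappa_\epsilon=\int_M\lambda D\,d\mu$;
\item[(ii)] $\displaystyle\lim_{\epsilon\to0}L^{-1}\,\EE\big[Y^2_{tL^2}\big]=2\int_MD\,F_\lambda(t)\,d\mu$ for every $t>0$;
\item[(iii)] $\displaystyle\lim_{\epsilon\to0}L\,K_\epsilon=\frac1{6\nu}\int_M\lambda D\,d\mu$.
\end{itemize}
\end{theorem}

\begin{cor}\label{cor:Anosov}
If $\varphi_t$ is Anosov and $\int f\,d\mu=0$, then {\rm (i)--(iii)} hold with constants $\lambda>0$ and $D\geq0$. Moreover, $D>0$ as soon as $\omega$ has a nonzero integral over some closed field line.
\end{cor}

For an ergodic field, (i) is \eqref{RRlaw} with constant exactly one. In general, each chaotic region contributes according to its own exponent, and the regular region does not contribute at this order. Statement (ii) connects the compound subdiffusion $\sqrt t$ of \cite{G}, seen for small $t$, with Rechester-Rosenbluth diffusion, seen for large $t$. In (iii), $1/(6\nu)$ is the parallel diffusivity of \eqref{FP}. The corollary applies, for instance, to the geodesic flow of a negatively curved surface and any non-exact closed form on that surface.

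\begin{remark}
Like \eqref{RRlaw} itself, the theorem takes the diffusion of field lines as a premise. We do not verify it for explicit Euclidean examples such as the ABC fields, and we do not know whether uniform integrability can be dropped. Random fields and the collisionless regime are not treated.
\end{remark}

Section \ref{sec:cell} sets up the cell problem and the regularizing operators. Section \ref{sec:ballistic} studies superpositions of ballistic solutions before the time $L/\lambda$, and Section \ref{sec:loss} shows that they become invisible afterwards. The comparison analysis and the proof of Theorem \ref{thm:main} are in Section \ref{sec:comparison}. Two computations are left to the appendices.

\section{Wellposedness and regularization of the cell problem}\label{sec:cell}
We write $U_ta:=a\circ\varphi_t$. This is a unitary group on $L^2(\mu)$ with generator $X$. For smooth $a$ and $b$,
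\begin{equation*}
\langle[X,\Delta]a,b\rangle=\langle\nabla Xa,\nabla b\rangle+\langle\nabla a,\nabla Xb\rangle=\frac{d}{dt}\Big|_{t=0}\langle\nabla U_ta,\nabla U_tb\rangle .
\end{equation*}
After the change of variables $x\mapsto\varphi_t(x)$, the time derivative falls on the metric only. Therefore
\begin{equation}\label{comm}
|\langle[X,\Delta]a,b\rangle|\leq C\|\nabla a\|\|\nabla b\|.
\end{equation}

\subsection{Variational formulation}
For $\alpha\geq0$, let $\kappa_\epsilon(\alpha)$ be the minimum \eqref{kappa} with the additional term $\alpha\|u\|^2$. It is simpler to work with
\begin{equation}\label{k}
k_\epsilon(\alpha):=\min_{u\in H^1(M)}\ \|f+Xu\|^2+\epsilon^2\|\nabla u\|^2+\alpha\|u\|^2 .
\end{equation}
The difference is negligible, since the triangle inequality gives
\begin{equation}\label{kk}
\big|\kappa_\epsilon(\alpha)^{1/2}-k_\epsilon(\alpha)^{1/2}\big|\leq\epsilon\|\omega\|.
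\end{equation}

\begin{lemma}\label{lemma:cell}
Problem \eqref{k} has a smooth minimizer $u$, unique up to a constant if $\alpha=0$ and unique otherwise. If $\alpha=0$, the flux $r:=f+Xu$ satisfies
\begin{equation*}
Xr=-\epsilon^2\Delta u,\qquad\langle f,r\rangle=k_\epsilon(0),\qquad\|\nabla r\|\leq C(1+\|\nabla u\|).
\end{equation*}
\end{lemma}
\begin{proof}
Existence, uniqueness and smoothness follow from the Lax-Milgram lemma and elliptic regularity. The first identity is the Euler-Lagrange equation, and pairing it with $u$ gives the second. Pairing it with $\Delta u$ gives
\begin{equation*}
0\geq\langle Xr,\Delta u\rangle=\langle\nabla r,\nabla(r-f)\rangle-\langle[X,\Delta]u,r\rangle,
\end{equation*}
and the last estimate follows from \eqref{comm}.
\end{proof}

\subsection{Regularization at a prescribed resolution}
For $0<h\leq1$ we set
\begin{equation*}
R_h:=(1-h^2\Delta)^{-1},\qquad|a|_h^2:=\langle a,(1-R_h)a\rangle.
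\end{equation*}
The seminorm $|a|_h$ measures the part of $a$ that is finer than $h$. The next lemma is proved in Appendix \ref{app:R}.

\begin{lemma}\label{lemma:R}
With constants independent of $h,h_0,h_1\in(0,1]$:
\begin{itemize}
\item[(a)] $\|a-R_ha\|\leq h\|\nabla a\|$, $h\|\nabla R_ha\|\leq\|a\|$ and $\|[X,R_h]a\|\leq Ch\|\nabla a\|$;
\item[(b)] $\|R_ha\|_\infty+h\|\nabla R_ha\|_\infty\leq C\|a\|_\infty$;
\item[(c)] there is a probability measure $\Pi_h$ on $M\times M$, with both marginals equal to $\mu$, such that
\begin{equation*}
2|a|_h^2=\int(a(x)-a(y))^2\,d\Pi_h,\qquad\int\dist(x,y)^2\,d\Pi_h\leq Ch^2;
\end{equation*}
\item[(d)] if $h_0<h_1$ and $a,Xa\in L^2$, then
\begin{equation*}
P:=\frac1{\log(h_1/h_0)}\int_{h_0}^{h_1}R_h\,\frac{dh}h\quad\text{satisfies}\quad\|[X,P]a\|\leq\frac{C\,|a|_{h_1}}{\log(h_1/h_0)}.
\end{equation*}
\end{itemize}
\end{lemma}
Averaging over many scales to gain a logarithm in a commutator, as in (d), is a device from the theory of transport equations \cite{BJ,Le}.

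\section{Ballistic transport along field lines}\label{sec:ballistic}
From now on the field lines are assumed to be diffusive.

\subsection{Superposition of ballistic solutions}
A {\em profile} is a compactly supported, piecewise smooth function $\psi:\RR\to\RR$ that does not depend on $\epsilon$. Its derivative $\psi'$, taken almost everywhere, is again a profile. We define
\begin{equation*}
J\psi:=L^{-1/2}\int_\RR\psi(t/L)\,U_tf\,dt.
\end{equation*}
Since $XU_tf=\partial_tU_tf$, an integration by parts gives $\|XJ\psi\|_\infty\leq CL^{-1/2}$. If $\psi$ is continuous except for a jump $[\psi]=\psi(0^+)-\psi(0^-)$ at the origin, it gives more precisely
\begin{equation}\label{XJ}
L\,XJ\psi=-\sqrt L\,[\psi]f-J\psi'.
\end{equation}

\begin{lemma}\label{lemma:iso}
Let $\psi,\phi$ be profiles and $A$ an invariant set. Then the family $\{(J\psi)^2\}_{L\geq1}$ is uniformly integrable, $\int_AJ\psi\,d\mu=0$, and
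\begin{equation*}
\int_AJ\psi\,J\phi\,d\mu\longrightarrow2D_A\int_\RR\psi\phi\,ds.
\end{equation*}
\end{lemma}
\begin{proof}
We have $T\int_Af\,d\mu=\int_AS_T\,d\mu=O(\sqrt T)$. Hence $f$, and therefore $J\psi$, has zero integral over $A$.

Let $Z(s):=L^{-1/2}S_{sL}$ for $s\in\RR$, so that $J\psi=-\int Z(s)\,d\psi(s)$. The increment $Z(s)-Z(s')$ equals $U_{s'L}Z(s-s')$. By Definition \ref{def:diff}, the functions $Z(s)^2$ are thus uniformly integrable for $L\geq1$ and $s$ in a bounded set. Jensen's inequality gives the same property for $(J\psi)^2$. By polarization,
\begin{equation*}
\int_AZ(s)Z(s')\,d\mu\longrightarrow D_A\big(|s|+|s'|-|s-s'|\big),
\end{equation*}
boundedly on compact sets. We integrate against $d\psi(s)d\phi(s')$. Both measures have total mass zero, so the limit is $-D_A\iint|s-s'|\,d\psi\,d\phi=2D_A\int\psi\phi$.
\end{proof}

To a function $v$ we associate the rescaled flux
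\begin{equation*}
\rho[v]:=\sqrt L\,f+L\,Xv,
\end{equation*}
which is $\sqrt L(f+Xu)$ for $u=\sqrt L\,v$. By \eqref{XJ}, $\rho[J\psi]=-J\psi'$ whenever $[\psi]=1$. The following identity is the duality behind the lower bound.

\begin{lemma}\label{lemma:dual}
Let $\phi$ be a continuous profile with $\phi(0)=1$, and let $A$ be invariant. For any family of Lipschitz functions $v=v_\epsilon$,
\begin{equation*}
\int_A\big(\rho[v]\,J\phi-v\,J\phi'\big)\,d\mu\longrightarrow2D_A.
\end{equation*}
\end{lemma}
\begin{proof}
Since $A$ is invariant, we may integrate by parts on $A$. By \eqref{XJ}, the integral equals $\sqrt L\int_AfJ\phi\,d\mu$, which does not depend on $v$. We may therefore take $v=J\psi$, where $\psi$ is continuous except for the jump $[\psi]=1$. By Lemma \ref{lemma:iso}, the limit is $-2D_A\int(\psi'\phi+\psi\phi')\,ds=2D_A$.
\end{proof}

\subsection{Narrow beams}
We next show that ballistic solutions have no details finer than $\epsilon$ as long as $|t|$ stays below $L/\lambda$.

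\begin{prop}\label{prop:narrow}
Let $\psi$ be a profile supported in $[-\tau,\tau]$, and let $A$ be an invariant set on which $\tau\lambda\leq\beta$. If $\gamma>\beta$ and $h=\epsilon^\gamma$, then $|\one_AJ\psi|_h\to0$.
\end{prop}
\begin{proof}
Let $\eta:=(\gamma-\beta)/4$.

\noindent{\em 1) Most beams stay narrow.} We claim that, for all $x\in A$ outside a set whose measure tends to zero,
\begin{equation}\label{beam}
\dist(x,y)\leq\epsilon^{\gamma-\eta}\quad\Longrightarrow\quad\dist(\varphi_tx,\varphi_ty)\leq\epsilon^\eta\ \text{ for }|t|\leq\tau L.
\end{equation}
By symmetry it suffices to consider $t\geq0$. Fix $t_0\geq1$ and put $m(x):=\log(1+\|d\varphi_{t_0}(x)\|)\geq0$. There is $r_0>0$ such that
\begin{equation*}
\dist(\varphi_{t_0}x,\varphi_{t_0}y)\leq e^{m(x)}\dist(x,y)\quad\text{whenever }\dist(x,y)\leq r_0.
\end{equation*}
By \eqref{lyap} and bounded convergence, $e(t_0):=\|m/t_0-\lambda\|_{L^1}\to0$ as $t_0\to\infty$. Let $n:=\lceil\tau L/t_0\rceil$ and $\Sigma:=\sum_{k<n}U_{kt_0}m$. Since $\lambda$ is invariant, $\|\Sigma-nt_0\lambda\|_{L^1}\leq nt_0e(t_0)$. For small $\epsilon$, Markov's inequality then gives
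\begin{equation*}
\mu\{x\in A:\Sigma(x)>(\beta+\eta)L\}\leq3\tau e(t_0)/\eta.
\end{equation*}
For the remaining $x\in A$, and $y$ as in \eqref{beam}, induction on $k\leq n$ shows that $\dist(\varphi_{kt_0}x,\varphi_{kt_0}y)\leq\epsilon^{2\eta}\leq r_0$. Intermediate times cost a factor depending only on $t_0$. The claim follows by letting $\epsilon\to0$ and then $t_0\to\infty$.

\noindent{\em 2) Conclusion.} Let $g:=\one_AJ\psi$, and let $(x,y)$ have law $\Pi_h$. By Lemma \ref{lemma:R}(c), $\dist(x,y)\leq\epsilon^{\gamma-\eta}$ with probability tending to one. Since $|\one_A|_h\to0$, the same holds for the event $\one_A(x)=\one_A(y)$. Together with \eqref{beam}, this gives $|g(x)-g(y)|\leq C\sqrt L\,\epsilon^\eta$ with probability tending to one. Both marginals of $\Pi_h$ are $\mu$, so $(g(x)-g(y))^2$ is uniformly integrable by Lemma \ref{lemma:iso}. Its expectation $2|g|_h^2$ thus tends to zero.
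\end{proof}

\section{Loss of resolution in the chaotic region}\label{sec:loss}

\subsection{Stable and unstable curves}
We use the following facts from Pesin theory: the decomposition into ergodic components, the stable manifold theorem and absolute continuity. See \cite{Pe,Ru,PS} and \cite[Chapters 7--9]{BaPe}. Given a number $\lambda>0$, we write $x\sim_sy$ if
\begin{equation*}
\limsup_{t\to+\infty}t^{-1}\log\dist(\varphi_tx,\varphi_ty)\leq-\lambda,
\end{equation*}
and $x\sim_uy$ if the same holds for the reversed flow.

\begin{theorem}[Pesin]\label{thm:Pesin}
Up to a null set, $\{\lambda>0\}$ is a countable disjoint union of invariant sets $\Lambda$ of positive measure, on each of which the flow is ergodic. Fix such a $\Lambda$, with exponent $\lambda$. There are a compact set $Q\subset\Lambda$ of positive measure, a number $t_1>0$, and $C^1$ curves $W^u(x)$ and $W^s(x)$ through each $x\in Q$, depending continuously on $x$, such that:
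\begin{itemize}
\item[(a)] $y\sim_ux$ for $y\in W^u(x)$, and $y\sim_sx$ for $y\in W^s(x)$;
\item[(b)] for $x,y\in Q$, the curve $W^u(x)$ meets the surface $\bigcup_{|t|\leq t_1}\varphi_t(W^s(y))$ transversally, at a single point $[x,y]$ that depends continuously on $(x,y)$;
\item[(c)] a $\mu$-null set meets $W^u(x)$ in a set of zero length for almost every $x\in Q$; and if $Z\subset W^u(x)$ has zero length, then $\{y\in Q:[x,y]\in Z\}$ is $\mu$-null.
\end{itemize}
\end{theorem}

For the rest of this section we fix $\Lambda$, and denote by $\mu_\Lambda$ the normalized restriction of $\mu$ to it. The next lemma is a version of Hopf's argument for sequences. The use of weak limits in that argument goes back to \cite{Ba,Co}.

\begin{lemma}[Asymptotic independence]\label{lemma:Hopf}
Let $a_n$ and $b_n$ be Lipschitz functions such that $\|a_n\|_\infty+\|b_n\|\leq C$ and $\|Xa_n\|+\|Xb_n\|\to0$. Assume that $a_n(x)-a_n(y)\to0$ whenever $x\sim_uy$, and that $b_n(x)-b_n(y)\to0$ whenever $x\sim_sy$. Then
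\begin{equation*}
\int a_nb_n\,d\mu_\Lambda-\int a_n\,d\mu_\Lambda\int b_n\,d\mu_\Lambda\longrightarrow0.
\end{equation*}
\end{lemma}
\begin{proof}
Truncating $b_n$ at the levels $\pm m$ preserves the hypotheses and changes the covariance by at most $C/m$. We may thus assume that $b_n$ is uniformly bounded. Passing to a subsequence, let $a$, $b$ and $c$ be the weak-$*$ limits of $a_n$, $b_n$ and $a_nb_n$ in $L^\infty(\Lambda)$. They are invariant, because $\|U_ta_n-a_n\|\leq|t|\|Xa_n\|$ and likewise for the other two sequences. By ergodicity they are constants, and we must show that $c=ab$.

Let $x$ and $y$ be independent random points, uniformly distributed in $Q$ with respect to $\mu$. By Theorem \ref{thm:Pesin}(c) and Fubini's theorem, the law of $[x,y]$ is absolutely continuous with respect to $\mu$. This law is carried by $\Lambda$. Indeed, the forward orbit of $[x,y]$ almost surely equidistributes to $\mu_\Lambda$, since that of $y$ does. By Birkhoff's theorem, $\mu$-almost every point with this property lies in $\Lambda$. Consequently,
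\begin{equation*}
\EE\big[(a_nb_n)([x,y])\big]\to c,\qquad\EE[a_n(x)]\to a,\qquad\EE[b_n(y)]\to b.
\end{equation*}
Since $[x,y]\sim_ux$, we have $a_n([x,y])-a_n(x)\to0$. Also $[x,y]\sim_s\varphi_ty$ for some $|t|\leq t_1$, so that almost surely
\begin{equation*}
|b_n([x,y])-b_n(y)|\leq|b_n([x,y])-b_n(\varphi_ty)|+\int_{-t_1}^{t_1}|Xb_n|(\varphi_sy)\,ds.
\end{equation*}
The right hand side tends to zero in probability. By independence,
\begin{equation*}
c=\lim\EE[a_n(x)b_n(y)]=ab.\qedhere
\end{equation*}
\end{proof}

\subsection{Testing at resolution $\epsilon^{-1}$}
The following proposition is the counterpart of Proposition \ref{prop:narrow}. It says that a test function of resolution $\epsilon^{-1}$ does not see ballistic solutions beyond the time $L/\lambda$.

\begin{prop}\label{prop:loss}
Along a sequence $\epsilon\to0$, let $g=g_\epsilon$ be Lipschitz functions with
\begin{equation*}
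\|g\|_\infty\leq C,\qquad\|\nabla g\|\leq C\epsilon^{-1},\qquad\|Xg\|\to0.
\end{equation*}
\begin{itemize}
\item[(i)] If a profile $\zeta$ vanishes on $(-\tau,\tau)$ with $\tau\lambda>1$, then $\int_\Lambda g\,J\zeta\,d\mu\to0$.
\item[(ii)] If $L\|Xg\|\to0$, then the variance of $g$ with respect to $\mu_\Lambda$ tends to zero.
\end{itemize}
\end{prop}
\begin{proof}
In case (ii), pick any $\tau>1/\lambda$. Choose $1<\gamma<\tau\lambda$, and set $\tilde g:=R_hg$ with $h=\epsilon^\gamma$. By Lemma \ref{lemma:R}(a,b), $\tilde g$ is uniformly bounded and
\begin{equation*}
\|\tilde g-g\|\to0,\qquad\|X\tilde g\|\to0,\qquad\|\nabla\tilde g\|_\infty\leq C\epsilon^{-\gamma}.
\end{equation*}
Let $a:=U_{-\tau L}\tilde g$. If $x\sim_uy$, then
\begin{equation*}
|a(x)-a(y)|\leq C\epsilon^{-\gamma}\dist(\varphi_{-\tau L}x,\varphi_{-\tau L}y)\leq\epsilon^{\tau\lambda-\gamma-o(1)}\to0.
\end{equation*}
Thus $a$ satisfies the hypotheses of Lemma \ref{lemma:Hopf}.

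(i) By linearity and time reversal, we may assume that $\zeta$ is supported in $[\tau,\infty)$. Then $J\zeta=U_{\tau L}b$, where $b:=J(\zeta(\cdot+\tau))$ involves only nonnegative times. If $x\sim_sy$,
\begin{equation*}
|b(x)-b(y)|\leq CL^{-1/2}\int_0^\infty\dist(\varphi_tx,\varphi_ty)\,dt\to0.
\end{equation*}
Moreover $\|Xb\|\to0$, and Lemma \ref{lemma:iso} gives $\|b\|\leq C$ and $\int_\Lambda b\,d\mu=0$. By Lemma \ref{lemma:Hopf},
\begin{equation*}
\int_\Lambda g\,J\zeta\,d\mu=\int_\Lambda ab\,d\mu+o(1)\longrightarrow0.
\end{equation*}

(ii) Take $b:=U_{\tau L}\tilde g$, which satisfies the hypotheses of Lemma \ref{lemma:Hopf} for the same reason as $a$. Both $a$ and $b$ are within $\|\tilde g-g\|+\tau L\|Xg\|=o(1)$ of $g$ in $L^2$. Their covariance tends to zero, and hence so does the variance of $g$.
\end{proof}

\section{Comparison analysis}\label{sec:comparison}
We treat all the values $\alpha=z/L^2$, $z\geq0$, at once. Define
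\begin{equation*}
\Phi(z,\lambda):=\sqrt z\,\coth(\sqrt z/\lambda),\qquad\Phi(0,\lambda):=\lambda,\qquad\Phi(z,0):=\sqrt z.
\end{equation*}
This is a continuous function on $[0,\infty)^2$. For $\tau>0$ we use the profile
\begin{equation*}
\psi_\tau(s):=\sgn(s)\,\frac{\sinh(\sqrt z(\tau-|s|))}{2\sinh(\sqrt z\,\tau)}\,\one_{|s|\leq\tau},
\end{equation*}
which for $z=0$ means $\sgn(s)(\tau-|s|)_+/(2\tau)$. It satisfies
\begin{equation}\label{psi}
[\psi_\tau]=1,\qquad2\int_\RR\big((\psi_\tau')^2+z\psi_\tau^2\big)\,ds=\Phi(z,1/\tau).
\end{equation}

\subsection{Approximation via ballistic solutions}
\begin{prop}\label{prop:upper}
For every $z\geq0$,
\begin{equation*}
\limsup_{\epsilon\to0}L\,k_\epsilon(z/L^2)\leq\int_MD\,\Phi(z,\lambda)\,d\mu.
\end{equation*}
\end{prop}
\begin{proof}
Fix $0<\delta<1/4$. We split $M$ into the finitely many invariant sets $A_k:=\{(k-1)\delta\leq\lambda<k\delta\}$, $k\geq1$, and define
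\begin{equation*}
\tau_k:=\frac{1-3\delta}{k\delta},\qquad v:=\sum_k\one_{A_k}J\psi_{\tau_k}.
\end{equation*}
Multiplication by $\one_{A_k}$ commutes with $X$, so $\rho[v]=-\sum_k\one_{A_k}J\psi'_{\tau_k}$. Lemma \ref{lemma:iso} and \eqref{psi} give
\begin{equation}\label{up}
\|\rho[v]\|^2+z\|v\|^2\longrightarrow\sum_kD_{A_k}\Phi(z,1/\tau_k).
\end{equation}

Let $P$ be the operator of Lemma \ref{lemma:R}(d), with $h_0=\epsilon^{1-\delta}$ and $h_1=\epsilon^{1-2\delta}$. We use $u:=\sqrt L\,Pv$ as a competitor in \eqref{k}. Its flux is
\begin{equation*}
\sqrt L(f+Xu)=P\rho[v]+\sqrt L(1-P)f+L[X,P]v.
\end{equation*}
The second term has norm at most $\sqrt L\,h_1\|\nabla f\|\to0$. Since $\log(h_1/h_0)=\delta L$, the third has norm at most $C\delta^{-1}|v|_{h_1}$. This tends to zero by Proposition \ref{prop:narrow}, because $\tau_k\lambda\leq1-3\delta$ on $A_k$. Finally, $\sqrt L\,\epsilon\|\nabla u\|\leq L\epsilon^\delta\|v\|\to0$.

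As $P$ is a contraction, the upper limit of $L\,k_\epsilon(z/L^2)$ is at most the limit in \eqref{up}. On $A_k$ we have $|1/\tau_k-\lambda|\leq C\delta$, and it remains to let $\delta\to0$.
\end{proof}

\subsection{Lower bound by duality}
\begin{prop}\label{prop:lower}
Let $z\geq0$, let $u$ be a minimizer of \eqref{k} with $\alpha=z/L^2$, and set $v:=u/\sqrt L$. Then
\begin{equation*}
\liminf_{\epsilon\to0}\big(\|\rho[v]\|^2+z\|v\|^2\big)\geq\int_MD\,\Phi(z,\lambda)\,d\mu.
\end{equation*}
\end{prop}
\begin{proof}
For an invariant set $A$, write $E_A(v):=\int_A(\rho[v]^2+zv^2)\,d\mu$. By Theorem \ref{thm:Pesin} and Fatou's lemma for series, it is enough to prove
\begin{equation}\label{goal}
\liminf_{\epsilon\to0}E_A(v)\geq D_A\,\Phi(z,\lambda)
\end{equation}
when $A=\{\lambda=0\}$ and when $A$ is one of the components $\Lambda$. We may assume that $D_A>0$. By Proposition \ref{prop:upper},
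\begin{equation}\label{apriori}
\|\rho[v]\|^2+z\|v\|^2+L^2\epsilon^2\|\nabla v\|^2\leq C.
\end{equation}

\noindent{\em 1) The regular region.} Let $A=\{\lambda=0\}$. There is nothing to prove if $z=0$. If $z>0$, Lemmas \ref{lemma:iso} and \ref{lemma:dual} and the Cauchy-Schwarz inequality give
\begin{equation*}
2D_A\leq\liminf E_A(v)\int_\RR\big(\phi^2+z^{-1}(\phi')^2\big)\,ds
\end{equation*}
for every continuous profile with $\phi(0)=1$. When $\phi$ approximates $e^{-\sqrt z|s|}$, the integral tends to $2/\sqrt z$, and \eqref{goal} follows. From now on $A=\Lambda$.

\noindent{\em 2) Tightness.} Choose $\tau_0>0$ so small that $\|d\varphi_t\|_\infty\leq Ce^{|t|/(2\tau_0)}$ for all $t$. In particular, $\tau_0\lambda\leq1/2$. Set
\begin{equation*}
v_0:=J\psi_{\tau_0},\qquad w:=v-v_0.
\end{equation*}
By Lemma \ref{lemma:iso}, $v_0^2$ and $\rho[v_0]^2$ are uniformly integrable. Also $\|\nabla v_0\|_\infty\leq C\sqrt L\,\epsilon^{-1/2}$. Since $L\,Xw=\rho[v]-\rho[v_0]$, estimate \eqref{apriori} yields
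\begin{equation}\label{w}
\|Xw\|\leq C/L,\qquad\|\nabla w\|\leq C/\epsilon.
\end{equation}
If $z=0$, we choose the free constant in $u$ so that zero is a median of $w$ on $\Lambda$. This does not affect $E_\Lambda(v)$. We claim that
\begin{equation}\label{tight}
\lim_{m\to\infty}\limsup_{\epsilon\to0}\mu\big(\Lambda\cap\{|w|>m\}\big)=0.
\end{equation}
For $z>0$, this follows from $\|w\|\leq C$. Suppose that it fails for $z=0$. Then there are sequences $\epsilon\to0$ and $m\to\infty$, and a fixed sign, along which $\mu(\Lambda\cap\{\pm w>m\})$ is bounded below. The function
\begin{equation*}
g:=\min\{1,(\pm w)_+/m\}
\end{equation*}
equals one on that set and vanishes on at least half of $\Lambda$. Its variance is therefore bounded below. But \eqref{w} gives $L\|Xg\|\leq C/m\to0$, which contradicts Proposition \ref{prop:loss}(ii).

\noindent{\em 3) Truncation.} For fixed $m$, let $w_m$ be the truncation of $w$ at the levels $\pm m$, and let $v_m:=v_0+w_m$. Almost everywhere on $\{|w|\leq m\}$ we have $v_m=v$ and $\rho[v_m]=\rho[v]$. On the complement, $\rho[v_m]=\rho[v_0]$ and $v_m$ lies between $v_0$ and $v$. Hence
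\begin{equation}\label{trunc}
E_\Lambda(v_m)\leq E_\Lambda(v)+\int_{\Lambda\cap\{|w|>m\}}\big(\rho[v_0]^2+zv_0^2\big)\,d\mu.
\end{equation}
By \eqref{tight} and uniform integrability, the last integral tends to zero when $\epsilon\to0$ and then $m\to\infty$.

\noindent{\em 4) The backward solution.} Fix $\tau>1/\lambda$ and $\eta>0$. On $[-\tau,\tau]$ we define
\begin{equation*}
\phi(s):=\frac{\cosh(\sqrt z(\tau-|s|))}{\cosh(\sqrt z\,\tau)},\qquad\zeta_1(s):=-\sgn(s)\frac{\sinh(\sqrt z(\tau-|s|))}{\cosh(\sqrt z\,\tau)}.
\end{equation*}
We extend $\zeta_1$ by zero. We extend $\phi$ continuously, so that it decreases linearly to zero on $\tau\leq|s|\leq\tau+\eta$ and vanishes beyond. Then $\phi'=\sqrt z\,\zeta_1+\zeta_2$, where $\zeta_2$ vanishes on $(-\tau,\tau)$, and
\begin{equation*}
\int_\RR(\phi^2+\zeta_1^2)\,ds\leq\frac2{\Phi(z,1/\tau)}+2\eta.
\end{equation*}
The cutoff term $\zeta_2$ does not contribute:
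\begin{equation*}
\int_\Lambda v_mJ\zeta_2\,d\mu=\int_\Lambda v_0J\zeta_2\,d\mu+\int_\Lambda w_mJ\zeta_2\,d\mu\longrightarrow0.
\end{equation*}
Indeed, the first integral tends to zero by Lemma \ref{lemma:iso}, since $\psi_{\tau_0}$ and $\zeta_2$ have disjoint supports. The second does so by \eqref{w} and Proposition \ref{prop:loss}(i). Lemma \ref{lemma:dual}, applied to $v_m$, now reads
\begin{equation*}
\int_\Lambda\big(\rho[v_m]\,J\phi-\sqrt z\,v_mJ\zeta_1\big)\,d\mu\longrightarrow2D_\Lambda.
\end{equation*}
By the Cauchy-Schwarz inequality and Lemma \ref{lemma:iso},
\begin{equation*}
\liminf_{\epsilon\to0}E_\Lambda(v_m)\geq\frac{D_\Lambda}{\Phi(z,1/\tau)^{-1}+\eta}.
\end{equation*}
We obtain \eqref{goal} from \eqref{trunc} by letting $m\to\infty$, $\eta\to0$ and $\tau\to1/\lambda$.
\end{proof}

For the minimizer, $L\,k_\epsilon(z/L^2)=\|\rho[v]\|^2+z\|v\|^2+L\epsilon^2\|\nabla u\|^2$. The last two propositions therefore have the following consequence.

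\begin{cor}\label{cor:limit}
For every $z\geq0$,
\begin{equation*}
L\,k_\epsilon(z/L^2)\longrightarrow\int_MD\,\Phi(z,\lambda)\,d\mu,
\end{equation*}
and the minimizers satisfy $\sqrt L\,\epsilon\|\nabla u\|\to0$.
\end{cor}

\subsection{Comparison with Fokker-Planck}
The operator \eqref{FP} is elliptic on $M\times\SS^2$, and the source in \eqref{K} has mean zero. Thus $G$ exists, is smooth, and is unique up to a constant.

\begin{prop}\label{prop:FP}
With $\chi:=1/(6\nu)$, we have $L(K_\epsilon-\chi k_\epsilon(0))\to0$.
\end{prop}
\begin{proof}
Let $H$ solve $-\mathcal GH=pf$. Since $pX$ is antisymmetric,
\begin{equation*}
K:=\nu\|\nabla_\theta H\|^2+\epsilon^2\|\nabla_xH\|^2=\langle H,pf\rangle.
\end{equation*}
The energy estimate for $G-H$ gives $|K_\epsilon^{1/2}-K^{1/2}|\leq2\epsilon\|\omega\|$, so it suffices to study $K$.

Let $H_i(x)$ be the average of $p^iH$ over $\SS^2$, for $i=0,1,2$. We average the equation against $1$ and $p$. Since $\Delta_\theta p=-2p$ and $p^2$ has mean $1/3$, we obtain
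\begin{equation}\label{moments}
XH_1=-\epsilon^2\Delta H_0,\qquad f=\chi^{-1}H_1-3XH_2-3\epsilon^2\Delta H_1.
\end{equation}
Moreover,
\begin{equation*}
K=\langle H_1,f\rangle,\qquad\|H_1\|^2\leq\chi K,\qquad\epsilon\|\nabla H_i\|\leq\sqrt K.
\end{equation*}
The middle inequality holds because the component of $H$ along the spherical harmonic $p$ is $3H_1p$.

Let $u$ and $r$ be as in Lemma \ref{lemma:cell} with $\alpha=0$, and write $k:=k_\epsilon(0)$ and $\delta:=\epsilon(1+\|\nabla u\|)$. Then $\|r\|^2\leq k$, and $\sqrt L\,\delta\to0$ by Corollary \ref{cor:limit}. Pairing the first equation in \eqref{moments} with $u$ gives
\begin{equation*}
K=\langle H_1,r\rangle+\epsilon^2\langle\nabla H_0,\nabla u\rangle\leq\sqrt K\big(\sqrt{\chi k}+\delta\big).
\end{equation*}
Pairing the second with $r$, and using Lemma \ref{lemma:cell}, gives
\begin{equation*}
k=\chi^{-1}\langle H_1,r\rangle+3\epsilon^2\langle\nabla H_2,\nabla u\rangle+3\epsilon^2\langle\nabla H_1,\nabla r\rangle\leq\sqrt K\big(\sqrt{k/\chi}+C\delta\big).
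\end{equation*}
The first inequality shows that $\limsup LK\leq\chi\lim Lk$. The second shows that $\liminf LK\geq\chi\lim Lk$, which is trivial when that limit is zero.
\end{proof}

We can now collect the results of this section.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Statement (i) is Corollary \ref{cor:limit} with $z=0$, combined with \eqref{kk}. Statement (iii) then follows from Proposition \ref{prop:FP}.

For (ii), set $V_\epsilon(t):=L^{-1}\EE[Y^2_{tL^2}]$. By Appendix \ref{app:msd}, $V_\epsilon$ is nondecreasing and, for $z>0$,
\begin{equation*}
\int_0^\infty e^{-zt}V_\epsilon(t)\,dt=\frac{2L\,\kappa_\epsilon(z/L^2)}{z^2}\longrightarrow\frac2{z^2}\int_MD\,\Phi(z,\lambda)\,d\mu.
\end{equation*}
For $\lambda>0$, the partial fraction expansion of $\coth$ gives
\begin{equation*}
\frac{\Phi(z,\lambda)}{z^2}=\frac\lambda{z^2}+\sum_{k\geq1}\frac{2\lambda}{z(z+\pi^2\lambda^2k^2)},
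\end{equation*}
which is the Laplace transform of $F_\lambda$. Likewise, $\Phi(z,0)/z^2=z^{-3/2}$ is the transform of $F_0$. Since $F_\lambda(t)\leq\lambda t+C\sqrt t$, the function $2\int DF_\lambda(t)\,d\mu$ is continuous in $t$. The continuity theorem for Laplace transforms \cite[XIII.1]{Fe} concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Anosov}]
A smooth volume-preserving Anosov flow is ergodic and has $\lambda>0$. For a smooth $f$ of mean zero, $S_T/\sqrt T$ converges in law to a centered Gaussian \cite{Ra}, and all its moments converge \cite{MT}. The field lines are therefore diffusive. The variance $2D$ vanishes only if $f$ is the derivative along the flow of a continuous function. In that case $\omega$ integrates to zero over every closed orbit.
\end{proof}

\begin{appendix}

\section{Proof of Lemma \ref{lemma:R}}\label{app:R}
The first two bounds in (a) follow from the spectral theorem. From $[X,R_h]=h^2R_h[X,\Delta]R_h$ and \eqref{comm} we get
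\begin{equation}\label{commR}
|\langle[X,R_h]a,b\rangle|\leq Ch^2\|\nabla R_ha\|\|\nabla R_hb\|
\end{equation}
for smooth $a$ and $b$. For smooth $b$, the left hand side equals $|\langle a,XR_hb-R_hXb\rangle|$. Hence \eqref{commR} extends to all $a\in L^2$ with $Xa\in L^2$. Since $\|\nabla R_ha\|\leq\|\nabla a\|$ and $h\|\nabla R_hb\|\leq\|b\|$, the last bound in (a) follows.

By the maximum principle, $R_h$ is a Markov operator. Thus $v=R_ha$ satisfies $|v|\leq\|a\|_\infty$ and $|h^2\Delta v|\leq2\|a\|_\infty$. The interior gradient estimate on balls of radius comparable to $h$ gives (b).

Define $\Pi_h$ by $\int a(x)b(y)\,d\Pi_h=\langle a,R_hb\rangle$. It is a symmetric probability measure with marginals $\mu$, and the identity in (c) follows by expanding the square. For the moment bound, apply $|a|_h\leq h\|\nabla a\|$ to the coordinates of a smooth embedding of $M$ in a Euclidean space.

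Finally, the spectral theorem gives
\begin{equation*}
\int_0^{h_1}h^2\|\nabla R_ha\|^2\,\frac{dh}h=\frac12|a|_{h_1}^2.
\end{equation*}
We integrate \eqref{commR} against $dh/h$ and apply the Cauchy-Schwarz inequality. Since $|b|_{h_1}\leq\|b\|$, this proves (d).

\section{Mean square displacement}\label{app:msd}
The following computation is classical for reversible processes \cite{DFGW}. Let
\begin{equation*}
\mathcal L:=X^2+\epsilon^2\Delta,\qquad b:=Xf+\epsilon^2\dive\omega,\qquad e_0:=\|f\|^2+\epsilon^2\|\omega\|^2.
\end{equation*}
It\^o's formula for local primitives of $\omega$ gives $Y_t=N_t+I_t$. Here $I_t=\int_0^tb(x_s)\,ds$, and $N_t$ is a martingale with $\EE[N_t^2]=2te_0$. Time reversal on $[0,t]$ preserves the law of the process, changes the sign of $Y_t$, and fixes $I_t$. Hence $\EE[Y_tI_t]=0$, and
\begin{equation*}
\EE[Y_t^2]=\EE[N_t^2]-\EE[I_t^2]=2te_0-2\int_0^t(t-s)\langle b,e^{s\mathcal L}b\rangle\,ds.
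\end{equation*}
On the other hand,
\begin{equation*}
\kappa_\epsilon(\alpha)=\min_u\big\{e_0-2\langle b,u\rangle+\langle u,(\alpha-\mathcal L)u\rangle\big\}=e_0-\langle b,(\alpha-\mathcal L)^{-1}b\rangle.
\end{equation*}
Comparing the two formulas, we obtain
\begin{equation*}
\int_0^\infty e^{-\alpha t}\,\EE[Y_t^2]\,dt=\frac{2\kappa_\epsilon(\alpha)}{\alpha^2},\qquad\alpha>0.
\end{equation*}
Since $\langle b,e^{s\mathcal L}b\rangle\geq0$, we also have $\frac d{dt}\EE[Y_t^2]\geq2\kappa_\epsilon(0)\geq0$.

\end{appendix}

\end{document}
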